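# A Sharp Threshold Bias for Maker–Breaker Subgraph Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the $H$-game with bias $b$, Maker and Breaker alternately claim one and $b$ edges of $K_n$, and Maker tries to build a copy of $H$. Bednarska and Łuczak showed that the threshold bias has order $n^{1/m_2(H)}$, and conjectured that it is asymptotic to a constant multiple of this function. We prove their conjecture for every graph that contains a cycle and whose maximum 2-density is attained by a single subgraph. This includes all cliques and all cycles. The main tools are a dense model of the game with finitely many vertex types, and a comparison principle showing that the value of this model converges.

## 1 Introduction

### 1.1 Overview

In each turn of the *$H$-game with bias $b$*, Maker claims one free edge of $K_n$, and then Breaker claims up to $b$ free edges. Maker wins if her graph eventually contains a copy of $H$. The *threshold bias* $b_H(n)$ is the least $b$ for which Breaker has a winning strategy. Its order of magnitude is governed by

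$$m_2(H)=\max\left\{\frac{e(F)-1}{v(F)-2}: F\subseteq H,\ v(F)\ge3\right\}.\tag{1}$$

Bednarska and Łuczak [4] conjectured that $b_H(n)/n^{1/m_2(H)}$ converges. We prove the following.

**Theorem 1.1.** *Let $H$ contain a cycle, and suppose that exactly one subgraph $H_0$ attains the maximum in (1). Then there is a constant $c_H>0$ such that*
$$b_H(n)=(c_H+o(1))\,n^{1/m_2(H)}.$$
*Moreover, $c_H=c_{H_0}$.*

When $H_0=H$, the graph is called *strictly 2-balanced*. Cliques and cycles are examples. The proof does not give the value of $c_H$, and it does not cover graphs with several densest subgraphs.

### 1.2 Biased Subgraph Games

Chvátal and Erdős [5] showed that $b_{K_3}(n)/\sqrt n$ lies asymptotically between $\sqrt2$ and $2$. Balogh and Samotij [2] improved the upper constant, and Glazik and Srivastav [12] lowered it to $\sqrt{8/3}$. For general graphs the basic result is the following.

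**Theorem 1.2 ([4]).** *If $H$ has at least two edges, then $b_H(n)=\Theta(n^{1/m_2(H)})$.*

Beyond the triangle, the known constants are far apart. For $C_4$ they are $0.16$ and $1.89$, due to Sowa and Srivastav [21, 22]. For $K_4$ they are $6\cdot10^{-6}$ and about $2.96$, due to Lüderssen, Nießen and Rathke [17], who also solved a variant of the triangle game in which Breaker may save moves. As recorded in [22], the conjecture was open for every graph containing a cycle.

### 1.3 Transference, Regularity and Comparison

From positional games we use the potential method of Erdős and Selfridge [8] and Beck [3], the box game of [5], and random play for Maker as in [4].

To pass from sparse to dense graphs we use dense models, following Conlon and Gowers [6] (see also Nenadov [18]), and the duality argument of [13, 19]. An adversary has too many choices for a union bound, so we first represent them by a family of size $\exp(o(n^{2-1/m_2(H)}))$. This device underlies the cores of Friedgut, Rödl, Ruciński and Tetali [10] and the container method [1, 20]. Our partitions come from the weak regularity lemma of Frieze and Kannan [11].

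To compare boards of different sizes we double variables, as in Crandall and Lions [7], and zoom in at a boundary point. Related methods for nonconvex Hamilton–Jacobi equations at junctions appear in [9, 15].

### 1.4 Outline of the Paper

- Section 2 deduces Theorem 1.1 from four lemmas.
- Section 3 introduces tame graphs and the counting tools.
- Sections 4–7 prove the four lemmas.
- Section 8 proves the facts about random graphs needed in Section 3.
- Section 9 contains open questions and a glossary.

**Notation.** Let $V=[n]$. A *pair* is an edge of $K_n$. A *kernel* is a function $X:V^2\to\mathbb R$. Graphs are symmetric $0$–$1$ kernels, and diagonal entries are ignored. All $L^1$ and $L^2$ norms and inner products are averages. Put
$$X(u,T)=\frac1n\sum_{w\in T}X(u,w),\qquad \|X\|_\square=\frac1{n^2}\max_{S,T}\Big|\sum_{S\times T}X\Big|,$$
and define $X(T,w)$ similarly. A *path* is a finite sequence $(X_t)$ of kernels. We let $\|X\|_*$ be the largest cut norm of a kernel $(u,w)\mapsto X_{t(u)}(u,w)$. Thus every row may be inspected at its own time.

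Suppose that $0\le Y\le1$, and that every row of $Y$ is within $\xi$ in $L^1$ of a function measurable with respect to a fixed partition with $k$ classes. Treating the classes separately gives
$$\|XY\|_\square,\quad \operatorname{avg}_u|\langle X(u,\cdot),Y(u,\cdot)\rangle|\ \le\ 2k\|X\|_\square+\xi\|X\|_\infty .\tag{2}$$
The rows of $Y$ are *flat* if for every $\xi$ there is such a partition with $k$ independent of $n$.

We use two standard facts [11, 16] about kernels bounded by $K$. First, each is within $\xi$ in cut norm of its average over a partition with $O_{K,\xi}(1)$ classes. Second, the density of a fixed graph whose edges carry such kernels is Lipschitz in each kernel with respect to the cut norm.

We write $a\gg b$ when $b$ is sufficiently small in terms of $a$ and the earlier constants. We take $n$ large and omit inessential roundings.

## 2 Outline of the Proof

### 2.1 Main Steps

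**Setup.** From now on $H$ is strictly 2-balanced and contains a cycle. Put $m=m_2(H)>1$ and $p=n^{-1/m}$, so that $n^{v(H)-2}p^{e(H)-1}=1$.

For a graph $M$, let $N_M(f)$ count the copies of $H$ that contain the pair $f$ and have all other edges in $M$. We call $f$ *closed* if $N_M(f)>0$. A free closed pair is a *threat*.

A *configuration on $e$* is a copy of $H$ containing $e$, with one further *marked* edge $f$. The remaining edges form its *body*. Let $D(e;M,X)$ count the configurations on $e$ with body in $M$ and marked edge in $X$. We write $D^\circ(e)$ when $X$ consists of all pairs. For symmetric kernels put
$$\lambda_\mu(e)=p^{e(H)-1}\sum_{H'\ni e}\ \prod_{g\in H'-e}\mu(g),\qquad
d_{\mu,W}(e)=p^{e(H)-1}\sum_{\text{conf. on }e}W(f)\prod_{g\in\text{body}}\mu(g).$$
Then $\lambda_{M/p}=N_M$ and $d_{M/p,X}=pD(\cdot\,;M,X)$. For bounded kernels we have the following Lipschitz property.

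> **(L)** The values $\lambda(uw)$ and $d(uw)$ change by at most a constant times the sum of the $L^1$ changes in row $u$, in row $w$, and in the whole of $\mu$ and $W$.

We need two auxiliary games.

**The reserve game with bias $b$.** A position consists of Maker's graph $M$ and the set $X$ of free pairs. In each turn Maker claims a free pair. Breaker then deletes any number $s$ of free pairs and *pays* $(s-b)_+$. He must leave no threat, and no free pair $e$ with $D(e;M,X)>b$.

**The model game.** Its parameters are $c,\kappa,L,R,\delta,x,\eta,R',\delta'$, where $\kappa,L,1/x,1/\eta$ are integers. Put $Q=2/\eta$. The state consists of symmetric kernels $\mu$ and $B$, initially $0$ and $1$. We write
$$\lambda=\lambda_\mu,\qquad W=Be^{-\lambda},\qquad d=d_{\mu,W}.$$
The game lasts $Ln/x$ rounds. Every $\delta n/x$ rounds, starting at the outset, Maker gives each vertex a new *tag* from $[R]$. Every $\delta'n$ rounds, Breaker does the same with his own tags from $[R']$.

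In a round Maker passes or makes a *step* $(u,P)$, where $u$ is a vertex and $P$ is a class of her tags. The *target* $G$ consists of those $w\in P\setminus\{u\}$ for which $uw$ has been targeted fewer than $\kappa/x$ times. The step has *income*
$$g=x\,\langle 1_GB(u,\cdot),(c-d(u,\cdot))_+\rangle,$$
and then raises $\mu(uw)$ by $xB(uw)$ for each $w\in G$. Hence $\mu\le\kappa$.

Breaker answers a step by naming an integer $q\le Q$ and making at most $q$ *cuts*. A cut $(u',T)$ consists of a vertex and a union of classes of his tags. It has *size* $s=W(u',T)$, and then sets $B(u'w)=0$ for $w\in T$.

A vertex may be the centre of at most $L/x$ steps and $Q$ cuts. Breaker minimizes, and Maker maximizes, the *penalty*
$$\frac1n\sum_{\text{steps}}(q\eta-g)_++\frac1n\sum_{\text{cuts}}(s-\eta)_++\operatorname{avg}_u\max_t\langle B_t(u,\cdot),(d_t(u,\cdot)-c)_+\rangle.\tag{3}$$
Let $\mathrm{val}_n$ be the value of this game.

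**Lemma 2.1.** *For fixed parameters, $\mathrm{val}_n$ converges.*

**Lemma 2.2.** *Let $H^+$ be a graph whose unique densest subgraph is $H$. For all $c,\kappa,L,R,\delta,h>0$ and all sufficiently small $x$ there are $\eta,R',\delta'$ such that, for large $n$, if $b_{H^+}(n)\le c/p$ then $\mathrm{val}_n\le h$.*

**Lemma 2.3.** *For all $c,\varepsilon>0$ there is $K$ such that for every $\rho>0$ there are $\kappa,L,R,\delta,h$ with the following property. Let $x$ be sufficiently small, let $\eta,R',\delta'$ be arbitrary, and let $n$ be large. If $\mathrm{val}_n\le2h$, then in the reserve game with bias $(c+3\varepsilon)/p$ Breaker can pay at most $\rho n^2$ while keeping Maker's degrees at most $Knp$.*

**Lemma 2.4.** *For all $c,\varepsilon,K>0$ there is $\rho>0$ such that the following holds for large $n$. If in the reserve game with bias $c/p$ Breaker can pay at most $\rho n^2$ while keeping Maker's degrees at most $Knp$, then $b_H(n)\le(c+14\varepsilon)/p$.*

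**Proof of Theorem 1.1.** Denote the given graph by $H^+$ and its densest subgraph by $H$. Fix $c>\liminf p\,b_{H^+}(n)$ and $\varepsilon>0$. Take $K$ from Lemma 2.3, then $\rho$ from Lemma 2.4 with $c+3\varepsilon$ in place of $c$, and then the parameters from Lemmas 2.3 and 2.2.

By Lemma 2.2, $\mathrm{val}_n\le h$ for infinitely many $n$. By Lemma 2.1, $\mathrm{val}_n\le2h$ for all large $n$. The other two lemmas now give $p\,b_H(n)\le c+17\varepsilon$ for all large $n$. Hence
$$\limsup p\,b_H(n)\le\liminf p\,b_{H^+}(n).$$
Since $b_{H^+}\le b_H$, both sequences converge to the same limit. It is positive and finite by Theorem 1.2. $\square$

### 2.2 Overview of the Proof Strategy

In the model, $\mu$ stands for $M/p$, and $B$ records what Breaker has not removed by choice. A pair escapes being closed with probability about $e^{-\lambda}$, so $W$ stands for the free pairs. After Maker claims $e$, Breaker spends about $d(e)/p$ moves on threats. The income is what he has left.

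**An illustration.** For the triangle,
$$d(uw)\approx\langle\mu(u,\cdot),W(w,\cdot)\rangle+\langle W(u,\cdot),\mu(w,\cdot)\rangle.$$
A star with $\Theta(\sqrt n)$ edges is invisible in the cut norm, but it changes one row of $d$ by a constant. This is how Maker wins in [5]. For this reason the model keeps individual vertices, and we work with $\|\cdot\|_*$. Counting arguments control only most vertices and pairs. The reserve pays for the exceptions, and Lemma 2.4 shows that Breaker can detect them early enough to do without it.

## 3 Tame Graphs and Counting

### 3.1 Tame Graphs

For a graph $F$ and $A\subseteq V(F)$, put $\dim A=|A|-e_F(A)/m$ and $\dim F=\dim V(F)$. Call $F$ *safe over* $S$ if $\dim A>\dim S$ for all $A\supsetneq S$. Call it *thin* if $\dim A>2-1/m$ whenever $|A|\ge3$.

In $H$ we have $\dim A\ge2-1/m$ for $|A|\ge2$, with equality only for edges and for $V(H)$. So the following hold for distinct edges $e,f$ of $H$.

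- $H-e$ has dimension $2$, and in it $\dim A>2$ for $e\subsetneq A\subsetneq V(H)$.
- $H-e-f$ has dimension $2+1/m$. It is safe over every vertex and over every edge of $H$, including $e$ and $f$.
- The graph $J_k$ obtained by gluing $k$ copies of graphs $H-e$ along their missing edges is thin. Indeed, a set containing both glued vertices has dimension at least $2$. Any other set induces proper subgraphs of $H$ with at most one common vertex.

An *extension* of a placement of $S$ is an injection $V(F)\to V$ extending it that maps the edges not inside $S$ into $M$. A kernel $\nu$ is *admissible* if $0\le\nu\le1+M/p$. Densities count injections only.

**Definition 3.1.** A graph $M$ is *$(K,\ell)$-tame* if the following hold for all $F$ with at most $\ell$ vertices.

- **(T1)** Each placement of each $S\subseteq V(F)$ has at most
$$2K^{e(F)}n^{\dim F-\dim S}+(\log n)^{3v(F)}\max_{A\supsetneq S}n^{\dim F-\dim A}$$
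extensions.
- **(T2)** $M$ contains at most $n^{\dim F}\log n$ copies of $F$.
- **(T3)** Every admissible $\nu$ has a *dense model* $\nu^\circ$, with $0\le\nu^\circ\le K$ and $\|\nu-\nu^\circ\|_\square\le1/\ell$. If $F$ is thin and its oriented edges carry admissible kernels, then replacing these by their models changes the density of $F$ by at most $1/\ell$.

We say *$K$-tame* when $\ell=\ell(n)\to\infty$ sufficiently slowly. Tameness passes to subgraphs. The next lemma is proved in Section 8.

**Lemma 3.2.** *Let $K=2K_0+1$.*

*(a) A random graph that contains each set $S$ of pairs with probability at most $(K_0p)^{|S|}$ is a.a.s. $K$-tame.*

*(b) By devoting $\lceil1/(K_0p)\rceil$ deletions per turn to the task, Breaker can keep Maker's graph $K$-tame, whatever else he deletes.*

Put $\gamma_0=1/(3e(H))$. Dimensions are multiples of $1/(e(H)-1)$, so (T1) gives:

> **(E)** If $F$ is safe over $S$, each placement of $S$ has $O(n^{\dim F-\dim S})$ extensions. At most $n^{\dim F-\dim S-2\gamma_0}$ of them use a prescribed further vertex.

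In particular, degrees are $O(np)$ and $D^\circ(e)=O(1/p)$. One new edge raises $D^\circ(e)$ by $o(1/p)$.

If two copies of $H$ share an edge $f$ and a further vertex, their union minus $f$ has dimension less than $2$. If they share two edges, their union minus these edges has dimension less than $2+1/m$. Also, $N_M$ is polylogarithmic by (T1). So (T2) gives:

> **(O)** For fixed $k$, there are in total $o(n^2)$ sets of $k$ copies, counted by the same $N_M(f)$, in which two copies meet outside $f$. Also $\sum_{e,f}(D(e;M,\{f\})-1)_+=o(n^2/p)$.

### 3.2 Counting at All Times

**Lemma 3.3.** *Let $M$ be $K$-tame. Give each oriented edge $g$ of $H-e$ kernels $0\le\nu_g\le K(1+M/p)$ and $0\le\mu_g\le K$, with $\|\nu_g-\mu_g\|_\square\le\alpha$. Suppose that some $\nu_g$ is bounded by $K$. Then the two densities of $H-e$ rooted at $e$ differ in $L^2$ by $O_K(\sqrt\alpha)+o(1)$.*

**Proof.** Expand the squared distance. Since $H-e-g$ is safe over $e$, (E) shows that pairs of embeddings meeting outside the roots contribute $o(1)$. What remains is a signed sum of four densities of $J_2$. By (T3) and dense counting, these agree up to $O_K(\alpha)+o(1)$. $\square$

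**Lemma 3.4.** *For all $K,\beta$ there is $\alpha>0$ with the following property. Let $M_t$ be an increasing path of $K$-tame graphs, and let $\mu_t$ be an increasing path of symmetric kernels with values in $[0,K]$. Suppose that $\|M/p-\mu\|_*\le\alpha$.*

*(a) If $X_t,W_t$ are decreasing symmetric paths with values in $[0,1]$ and $\|X-W\|_*\le\alpha$, then*
$$\big\|\max_t|d_{M_t/p,X_t}-d_{\mu_t,W_t}|\big\|_1\le\beta .$$

*(b) There are a kernel $Z\ge0$ with $\|Z\|_1\le\beta$, and paths $E^\pm$ with $|E^\pm|\le1$ and $\|E^\pm\|_*=o(1)$, such that*
$$e^{-\lambda_{\mu_t}}-Z+E_t^-\ \le\ 1[N_{M_t}=0]\ \le\ e^{-\lambda_{\mu_t}}+Z+E_t^+ .$$

**Proof.** Let $\beta\gg\xi\gg\alpha$. For each $u$, split time into $O(1/\xi)$ intervals on which row $u$ of $\mu$ and of $W$ varies by at most $\xi$ in $L^1$. Do the same for the whole kernels. A pair $uw$ and a time $t$ determine three intervals: one of $u$, one of $w$, and a global one.

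By monotonicity, each count at $(uw,t)$ lies between two *static* counts. In these, the edges at $u$, the edges at $w$ and the other edges are evaluated at suitable endpoints of the respective intervals. By (L), the static counts for $(\mu,W)$ are within $O(\xi)$ of the true ones.

For each triple of interval indices, Lemma 3.3 applies to the static counts in (a). The total error is $O(\xi+\xi^{-3}\sqrt\alpha)+o(1)$, which proves (a).

For (b), let $N'$ be one of the static bounds for $N_M$, and let $\lambda'$ be the same expression in the dense models. Fix a rectangle $S\times T$, and absorb its indicator into the kernels at the roots. By (O) and by (T3) for $J_k$,
$$\sum_{S\times T}\binom{N'}k=\sum_{S\times T}\frac{(\lambda')^k}{k!}+o(n^2)$$
for each fixed $k$. Since $\lambda'$ is bounded, the Bonferroni inequalities give $\|1[N'=0]-e^{-\lambda'}\|_\square=o(1)$. By Lemma 3.3, $\lambda'$ is within $O(\sqrt\alpha)+o(1)$ in $L^1$ of the static count for $\mu$.

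Let $Z$ be $O(\xi)$ plus the sum of these last absolute differences over all triples. Let $E_t^\pm(u,w)$ be the value of $1[N'=0]-e^{-\lambda'}$ for the relevant bound and triple. When $t=t(u)$, the triple is selected by conditions on $u$ alone and by conditions of the form $s(w)\le t(u)$. The latter have flat rows, as one sees by sorting the vertices by $s(w)$. So (2) gives $\|E^\pm\|_*=o(1)$. $\square$

### 3.3 Regularity

**Lemma 3.5.** *For all $K,\xi$ there is $k$ with the following property. For symmetric $\mu,W$ with values in $[0,K]$, there is a partition with at most $k$ classes such that every row $u$ of $\lambda_\mu$ and $d_{\mu,W}$ is within $\xi$ in $L^1$ of a measurable function. This remains true if the entries of $\mu,W$ at $u$ are changed arbitrarily within $[0,K]$. For monotone paths, one partition serves for all times.*

**Proof.** Take a weak regularity partition for $\mu$ and $W$. With $u$ fixed, the edges at $u$ act as bounded vertex weights. Average all other kernels over the partition. The resulting function of $w$ is measurable up to $O(1/n)$, and dense counting bounds the error against every test function $V\to[-1,1]$.

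For paths, take a common refinement over boundedly many times, between which the kernels change little in $L^1$. $\square$

The next lemma lets us choose partitions while the game is being played.

**Lemma 3.6.** *Let $\mathcal P_1,\mathcal P_2,\dots$ be successively finer partitions, and let $\Pi_j$ average each row over the classes of $\mathcal P_j$. Let $D_1,\dots,D_k$ be kernels with indices $j(i)$ such that*
$$\|D_i\Pi_{j(i)}\|_\square\le\gamma,\qquad\|D_i-D_i\Pi_{j(i)+1}\|_\square\le\gamma .$$
*Suppose that $\sum_i\|D_i\|_1\le A$ and that $\sum_{j(i)=j}|D_i|(V,w)\le\tau$ for all $j,w$. Then for every $T\subseteq V$ both*
$$\sum_i\operatorname{avg}_u|D_i(u,T)|\qquad\text{and}\qquad\operatorname{avg}_w\max_j\Big|\sum_{j(i)\le j}D_i(T,w)\Big|$$
*are at most $2\sqrt{A\tau}+4k\gamma$.*

**Proof.** Put $\Delta_j=\Pi_{j+1}-\Pi_j$. Replacing $D_i$ by $D_i\Delta_{j(i)}$ costs at most $4k\gamma$. The first quantity is then at most $\sum_i\operatorname{avg}_{u,w}|D_i(u,w)|\,|\Delta_{j(i)}1_T(w)|$. This is at most $\sqrt{A\tau}$ by Cauchy–Schwarz, since $\sum_j\|\Delta_j1_T\|_2^2\le1$.

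The second quantity becomes the expected maximum of a martingale in $w$ with total variance at most $A\tau$. Apply Doob's inequality. $\square$

## 4 The Value Converges (Proof of Lemma 2.1)

### 4.1 Types

Fix $\xi>0$ and divide the model game into *phases* of $\xi n$ rounds. The *type* of a vertex lists all its tags and, in order, the moves centred at it. For each move it records the phase, the current retagging periods, the tags defining the move and, for a step, the number $q$. The number of types is independent of $n$. The *Maker-type* omits everything concerning Breaker, so the number of Maker-types is also independent of $R'$ and $\delta'$.

Fix a vertex $u$ and a time $t$. Only $O(\xi n)$ vertices $w$ move in the phase containing $t$ or in a phase in which $u$ moves. Here the implicit constant depends only on $L,x,\eta$. For any other $w$, the history of $uw$ up to time $t$ is determined by the final type of $w$. This gives the following.

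**Observation 4.1.** *The rows of all the $B_t$ are flat. The targets of steps are flat, with bounds independent of $R'$ and $\delta'$.*

Every quantity in (3) belongs to a vertex $u$ and a time $t$. Recompute it after ignoring the moves of other vertices in the current phase, and after setting to zero the entries of pairs whose ends moved in the same earlier phase. Apart from $O(\xi n)$ rows other than $u$, each row changes in $O(\xi n)$ entries. By (L), the penalty changes by $O(\xi)$.

Up to $o(1)$, the recomputed penalty is a Lipschitz function of the final type frequencies. Since $\xi$ is arbitrary, it suffices to prove convergence for such payoffs. The difficulty is that the available moves change when a type is almost absent.

### 4.2 A Comparison Principle

Let $\Omega=[0,\infty)^k\times\mathbb R^l$. A *scheme* is an operator on functions on the integer points of $\Omega$, of the form
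$$Tf(z)=\max_i\min_j\big(r_{ij}+f(z+\Delta_{ij})\big).$$
The options $i$, and the replies $j$ to each, range over nonempty subsets of fixed finite sets and never lead out of $\Omega$. These subsets depend on $z$ only through its first $k$ coordinates, each truncated at some constant. Let $\Delta$ bound all $|\Delta_{ij}|$. Two facts are immediate.

- **(S1)** Adding an $a$-Lipschitz function to $f$ changes $Tf-f$ by at most $a\Delta$.
- **(S2)** If $z$ maximizes $f-g$ within distance $\Delta$ of $z$, then $(Tf-f)(z)\le(Tg-g)(z)$.

Let $O\subseteq\Omega$ be relatively open. Call $\varphi$ a *subsolution* on $O$ if it is a locally uniform limit of $f_n(r_n\cdot)/r_n$, where $r_n\to\infty$, the $f_n$ are uniformly Lipschitz, and $Tf_n-f_n\ge\varepsilon$ on $r_nO$ for some $\varepsilon>0$. Define a *supersolution* $\psi=\lim g_n(R_n\cdot)/R_n$ likewise, with $Tg_n-g_n\le-\varepsilon$. The scales $r_n$ and $R_n$ are unrelated.

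**Lemma 4.2.** *If $\varphi$ is a subsolution and $\psi$ a supersolution on $O$, then $\varphi-\psi$ has no local maximum in $O$.*

**Proof.** We use induction on $k$. Suppose that $z$ is a local maximum. If one of its first $k$ coordinates is positive, that coordinate is locally unconstrained and induction applies.

*Step 1: removing the unconstrained coordinates.* By (S1) we may make the maximum strict. Write points as $(x,y)$ with $y\in\mathbb R^l$. For large $A$, the function
$$\varphi(x,y)-\psi(x,y')-A|y-y'|^2$$
attains its maximum over a compact product neighbourhood at a relatively interior point $(x_0,y_0,y_0')$. Put $\zeta=2A(y_0-y_0')$ and, with $y$ ranging over that neighbourhood,
$$\tilde\varphi(x)=\max_y\big[\varphi(x,y)-\zeta\cdot y-3A|y-y_0|^2\big],\qquad
\tilde\psi(x)=\min_y\big[\psi(x,y)-\zeta\cdot y+3A|y-y_0'|^2\big].$$
Expanding $|y-y'|^2$ about $(y_0,y_0')$ shows that $\tilde\varphi-\tilde\psi$ is maximal at $x_0$, where the only optimizers are $y_0$ and $y_0'$.

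Apply the same operations, suitably rescaled, to $f_n$ and $g_n$, optimizing over integer $y$. For $x$ near $x_0$ and $n$ large, the optimizers lie where the quadratic terms have arbitrarily small slope. So near $x_0$ the functions $\tilde\varphi,\tilde\psi$ are a subsolution and a supersolution for the scheme on $[0,\infty)^k$ with rewards $r_{ij}+(0,\zeta)\cdot\Delta_{ij}$.

If $k=0$, the number $T0$ is then both positive and negative, which is absurd. Otherwise we may assume that $l=0$ and $z=0$. After rescaling, $f_n(0)=g_n(0)=0$, the closed unit ball of $\Omega$ lies in $O$, and $\varphi\le\psi$ on it.

*Step 2: zooming in erases small errors.* Let $\Sigma$ be the unit sphere of $\Omega$, and let $a=\varepsilon/(2\Delta)$. Put $F_r=f_n(r\cdot)/r$ and $G_R=g_n(R\cdot)/R$. We claim that there is $r_0$ such that, for all $n$, $r_0\le r\le r_n$ and $r_0\le R\le R_n$,
$$F_r\le G_R+a/4\ \text{ on }\Sigma\quad\Longrightarrow\quad F_{r/4}\le G_{R/4}\ \text{ on }\Sigma.\tag{4}$$
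Otherwise take counterexamples with $r,R\to\infty$, and subsequential limits $\varphi',\psi'$ of $F_r,G_R$. Let $\chi(x)=a\min(|x|,\frac12-|x|)$. By (S1), $\varphi'+\chi$ is a subsolution.

The function $\varphi'+\chi-\psi'$ is nonpositive on $\Sigma$ and at $0$. By induction it has no local maximum elsewhere in the ball, so it is nonpositive throughout. Hence $\varphi'-\psi'\le-a/4$ on $|x|=1/4$, contrary to the choice of the counterexamples.

*Step 3: making the scales equal.* Fix a large $n$, and by symmetry assume $r_n\le R_n$. Call $(r,R)$ *good* if $F_r\le G_R$ on $\Sigma$. By (4), $(r_n/4^i,R_n/4^i)$ is good for each bounded $i\ge1$.

By equicontinuity, the restrictions of the $F_r$ to $\Sigma$ are covered by $P$ sets of diameter $a/4$, with $P$ independent of $n$. So $F_{r_n/4^i}$ and $F_{r_n/4^j}$ are within $a/4$ for some $1\le i<j\le P+1$.

Put $r=r_n/4^j$. Given a good pair $(r,R)$, we may replace $r$ by $r_n/4^i$ and apply (4) $j-i$ times. Thus $(r,R/4^{j-i})$ is good. Repeating, we reach a good pair with $1\le R/r\le4^P$.

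Now multiply $r$ by the $N$th root of this ratio and apply (4), and do so $N$ times. For a large constant $N$, each multiplication changes $F_r$ by at most $a/4$. We obtain a good pair $(r,r)$ with $r$ of order $r_n$.

The function $f_n-a|\cdot|-g_n$ now vanishes at $0$ and is negative within distance $\Delta$ of $r\Sigma$. Its maximum over the integer points of the ball is therefore interior. There (S1) and (S2) give $\varepsilon/2\le-\varepsilon$, a contradiction. $\square$

### 4.3 Backward Induction

A position is a vector $z$ of type counts. Extend the payoff to a bounded Lipschitz function $\omega$ on the orthant, and use the terminal payoff $n\omega(z/n)$ for every $z$.

Adding one vertex changes the value of any position by $O(1)$, since either player can ignore it. Maker disregards cuts centred at it. Breaker treats a step centred at it as a pass, and answers with $q=0$. All other vertices receive the same types as without it.

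Break time at the ends of phases and at retaggings. We show backwards that the rescaled value functions converge locally uniformly. A retagging preserves convergence, since in the limit it is a maximum or minimum over fractional retaggings.

Between consecutive breaks, the value $f_n(z,s)$ with $s$ rounds left satisfies $f_n=Tf_n$ for a fixed scheme, in which $s$ is an unconstrained coordinate that drops by one. Define $f_n$ in this way for all $s\ge0$. It is $O(n)$, and it is uniformly Lipschitz in $z$ and hence in $s$.

Two subsequential limits $\varphi,\psi$ agree at $s=0$. If $\varphi>\psi$ somewhere, then for $1\gg\varepsilon\gg\varepsilon'$ the function
$$(\varphi-\varepsilon s-\varepsilon'|z|)-(\psi+\varepsilon s)$$
attains a positive maximum with $s>0$. This contradicts Lemma 4.2. So the limit is unique, and Lemma 2.1 follows. $\square$

## 5 From the Board to the Model (Proof of Lemma 2.2)

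First let $H^+=H$. Fix a winning strategy for Breaker on the board, with bias $b\le c/p$, and any strategy for Maker in the model. We describe a random reply whose penalty is a.a.s. at most $h$.

In this section $C$ depends only on $H,c,\kappa,L$. Let $\Lambda_0-1$ bound $\lambda_\mu$ for all $\mu\le\kappa$, and put $A=2e^{\Lambda_0}$.

### 5.1 The Simulation

**Lemma 5.1.** *Let $x\gg\eta$. A stream of distinct pairs can be processed online as follows. After every $\eta n$ arrivals, at most one star of $\eta n$ waiting pairs is released. At most $xn^2$ pairs are discarded in total. The waiting pairs always have maximum degree at most $xn$.*

**Proof.** Let $x\gg\theta,1/k\gg\eta$. Divide the stream into blocks of $\theta n^2$ pairs. A vertex is *heavy* once it meets $xn/2$ pairs of the current block. Discard arrivals with two heavy ends. There are $O(\theta n^2/x^2)$ of these in total. File every other pair under one end so that its other end is not heavy.

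Measure files in units of $\eta n$. After each unit of arrivals, release one unit from the largest file if possible, and then discard every file holding at least $k$ units.

The arrivals and the release raise the sum of the squared file sizes by at most $2$. Discarding a file lowers it by at least $k^2$ and loses at most $k+1$ units. So $O(n^2/k)$ pairs are lost in this way. At the end of each block discard everything, losing $O(k\eta n^2/\theta)$ pairs in total. Degrees never exceed $xn/2+(k+2)\eta n$. $\square$

Fix such an $\eta\le x^2$. We maintain a graph $M$, a weight $U$ and a *cumulative hazard* $\Lambda$, initially $\emptyset$, $1$ and $0$. A step with centre $u$ and target $G$ is simulated by $Axnp$ *trials*.

In a trial, choose $w\in V$ uniformly and accept $uw$ with probability $1_G(w)U(uw)/A$. An accepted pair joins $M$. If it is free on the board, Maker claims it there and Breaker replies. Let $M'\subseteq M$ be her graph on the board.

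For each pair $f$, let $\pi(f)$ be the conditional probability that the trial accepts a pair $e$ with $D(e;M,\{f\})>0$. If $\Lambda(f)\le\Lambda_0$, set $U(f)=0$ when this happens, and divide $U(f)$ by $1-\pi(f)$ when it does not. Then add $\pi(f)$ to $\Lambda(f)$. Thus trials change $U$ by martingale increments.

Each vertex is the centre of at most $ALnp$ trials. Sampling the vertices $w$ in advance shows that Lemma 3.2(a) applies with $K_0=2AL$. We abort in the unlikely event that $M$ ceases to be tame. By (E), $\pi(f)=o(1)$, so $U\le A$, and a trial changes $U$ by at most $C/p$ in total.

Call a pair claimed by Breaker *voluntary* if it is not closed by $M$ at that moment. Feed the voluntary pairs to Lemma 5.1. After the step, the model Breaker names as $q$ the number of stars released during it. For each such star, with centre $u'$ and leaves $S$, we set $U(u'w)=0$ for $w\in S$, and he makes a cut centred at $u'$. The bounds involving $Q$ hold when $x$ is small.

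### 5.2 Choosing the Cuts

**Lemma 5.2.** *For every $\alpha>0$ there are $R',\delta'$ and a rule for Breaker's tags and cuts such that a.a.s. $\|U-B\|_*\le\alpha$.*

**Proof.** Use phases of $\xi n$ rounds, where $\alpha,1/Q\gg\xi$. The *layer* of a cut consists of its phase and its ordinal among the cuts at its centre. Order the layers lexicographically. Each layer $j$ has its own evolving partition, and Breaker's tags record all these partitions.

For a star $(u,S)$ in layer $j$ and a current class $P$ of that layer, put $y_P=U(u,S\cap P)/U(u,P)$, with $0/0=0$. Include $P$ in the cut $T$ with probability $y_P$. The *residual* of the layer is the kernel with rows
$$r_j(u,\cdot)=(1_S-1_T)U(u,\cdot)=(1_S-y)U(u,\cdot)+(y-1_T)U(u,\cdot).$$

For any $\alpha_j>0$ we can ensure $\|r_j\|_\square\le\alpha_j$ with a bounded number $k(\alpha_j)$ of classes. Start with classes of size at most $\theta n$, where $\alpha_j\gg\theta$. Azuma's inequality and a union bound over the $4^n$ rectangles control the second summand. The first summand has mean zero on each current class. Every $\theta n$ rounds, refine the partition so that it is weakly regular, with sufficient precision, for the rows of this summand produced in those rounds. Lemma 3.6 then applies with $\tau=AQ\theta$.

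Let $E=U-B$. A cut changes its row of $E$ to $(1-1_T)E-r_j$, and a trial adds a martingale increment.

Fix times $t(u)$. Let $m_{ii'}(u,w)$ be the sum of the increments at $uw$ up to time $t(u)$ that occur when $u$ and $w$ have had exactly $i$ and $i'$ cuts. There are at most $Cn^2p$ trials, each of total size at most $C/p$. By Azuma's inequality, a deviation of order $n^2$ on a given rectangle has probability $e^{-\Omega(n^2p)}$. There are only $e^{O(n\log n)}$ choices of times and rectangles. So a.a.s. all the $m_{ii'}$ have cut norm $o(1)$.

Unrolling the recursion expresses $E_{t(u)}(u,w)$ as a sum of terms $-r_j(u,w)$, $-r_j(w,u)$ and $m_{ii'}(u,w)$, each multiplied by the factors $1-1_T$ of the later cuts at $u$ and $w$. In this formula, order the cuts by layers, and ignore the cuts at $w$ in the phase of $t(u)$. This affects $O(Q^2\xi n)$ vertices $w$ for each $u$, each by $O(AQ^2)$.

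A factor belonging to layer $j$ now has its rows or its columns measurable with respect to a partition with at most $2k(\alpha_j)$ classes. By (2) and its transpose,
$$\|E\|_*\le\sum_j2\alpha_j\prod_{j'>j}\big(4k(\alpha_{j'})\big)^2+O(AQ^4\xi)+o(1).$$
Choose the $\alpha_j$ starting from the last layer. $\square$

### 5.3 The Penalty Is Small

Call a quantity *negligible* if it can be made arbitrarily small by decreasing $\alpha$, with $x$ and $\eta$ fixed.

**Maker's graph.** For $i\le L/x$, define three kernels whose row $u$ describes the $i$th step at $u$:

- $\mu^i(u,\cdot)=x1_GB(u,\cdot)$;
- $a^i(u,\cdot)$ is the average of $x1_GU(u,\cdot)$ over the trials of the step;
- $M^i(u,\cdot)$ indicates the pairs added to $M$ in the step.

By Lemma 5.2, Observation 4.1 and (2), $\|a^i-\mu^i\|_\square$ is negligible. Only $o(n^2p)$ acceptances are repetitions, so Azuma's inequality gives $\|M^i/p-a^i\|_\square=o(1)$.

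Row $u$ of $M_t/p-\mu_t$ is made of the steps centred at $u$ and of the steps centred elsewhere. Group the latter into phases of $\xi n$ rounds. The complete phases are controlled by the cut norms just estimated. The incomplete phase has model mass at most $\xi$ in each row, and the same estimates bound its real mass on average. Since $\xi$ is arbitrary,
$$\|M/p-\mu\|_*\ \text{ is negligible at times between steps, and at most $Cx$ in general.}\tag{5}$$

**The hazard.** We claim that
$$\big\|\max_t|\Lambda_t-\lambda_t|\big\|_1\le Cx.\tag{6}$$
By (O), counting configurations with multiplicity changes $\Lambda$ by $o(1)$ in $L^1$. A step then adds to $\Lambda$ an amount between the values of $d_{M/p,a}$ before and after it, where $a$ is its row of $a^i$, symmetrized. It adds to $\lambda$ an amount between the values of $d_{\mu,a'}$ before and after it, where $a'$ is its row of $\mu^i$, symmetrized.

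Divide time into blocks of $n$ rounds. Group the contributions to each pair $f$ by block, by $i$, and by whether the centre lies in $f$. Bound each group from above and below as follows: evaluate the body edges at the centre at the ends of the step, and the other body edges at the ends of the block. By Lemma 3.3 and (5), the resulting bounds for $\Lambda$ and for $\lambda$ differ negligibly in $L^1$.

A step changes its row of $\mu$ by at most $x$, and a block changes $\|\mu\|_1$ by at most $2x$. So the gaps between the upper and lower bounds for $\lambda$ sum to at most $Cx$ in $L^1$. Finally, at any time the groups of $f$ that are in progress carry at most $Cx$ of $\lambda(f)$. They involve at most one step centred in $f$, and at most $n$ other steps, each contributing at most $Cx/n$. This proves (6).

**The free pairs.** Let $X_t$ be the set of free, unclosed pairs with $U_t>0$. Call a pair *defective* if it is discarded, joins $M$, or reaches $\Lambda>\Lambda_0$. By (6), there are at most $Cxn^2$ defective pairs.

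A nondefective pair with $U_t>0$ has $U_t=e^{\Lambda_t+o(1)}$. It lies in $X_t$ unless it is waiting or was released in the current step, and these exceptions have degrees at most $Cxn$.

By Azuma's inequality, it follows that $|M\setminus M'|\le Cxn^2p$. It also follows from (6) that $\|X-Ue^{-\lambda}\|_*\le Cx$. The rows of $e^{-\lambda}$ are flat by Lemma 3.5, with bounds independent of $R',\delta'$. Hence
$$\|M'/p-\mu\|_*\le Cx,\qquad\|X-W\|_*\le Cx.$$

Let $D'_t(e)$ be the number of $f\in X_t$ with $D(e;M'_t,\{f\})>0$. By Lemma 3.4(a) and (O), there is a kernel $Y\ge0$ such that
$$pD'_t\ge d_t-Y\quad\text{for all }t,\tag{7}$$
and $\|Y\|_1$ is arbitrarily small when $x$ is small.

Breaker's strategy is winning, so $D'_t(e)\le b$ for every free $e$ at Maker's turn. If she claims $e$, he must claim those $D'_t(e)$ pairs, and so he makes at most $b-D'_t(e)$ voluntary claims.

**The three terms of (3).** By Azuma's inequality and (7), a.a.s. for every $u$ and $i$ the $i$th step at $u$ satisfies
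$$q\eta\le\eta+\langle a^i(u,\cdot),(c-d(u,\cdot))_++Y(u,\cdot)\rangle+o(1).$$
By Lemma 3.5 and (2), replacing $a^i$ by $\mu^i$ against $(c-d)_+$ has negligible total cost, and produces the income. So the first term is at most $Cx+C\|Y\|_1$.

The size of a cut is the decrease in its row of $B$, weighted by $e^{-\lambda}$. By the same two facts, we may replace $B$ by $U$ at negligible total cost. For a star $(u,S)$ the result is at most
$$\eta+C\big\langle1_S,\max_t|\Lambda_t-\lambda_t|(u,\cdot)\big\rangle+o(1).$$
The stars are edge-disjoint, so by (6) the second term is at most $Cx$.

In the third term use $B\le AW$. By Lemma 3.5 and (2), replacing $W$ by $X$ has a cost that tends to zero with $x$. On $X$ we have $d-c\le Y$ by (7). So the penalty is at most $h$ for small $x$.

### 5.4 A Unique Densest Subgraph

For general $H^+$, the graph $F=H^+-E(H)$ is safe over $V(H)$ and over each of its edges. It remains so if $p$ is replaced by $p'=pn^{-\xi}$ for a small constant $\xi$. By Spencer's theorem [23], for a rooted graph that is safe at density $p'$, a.a.s. every placement of the roots has $(1+o(1))$ times the expected number of extensions in $G(n,p')$.

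Before the simulation, Maker tries to claim the edges of $G(n,p')$ in random order. Breaker takes $o(n^2)$ pairs meanwhile, so a.a.s. she misses an $o(1)$ fraction of these edges. Each edge lies in an $O(1/(n^2p'))$ fraction of the embeddings of $F$. Hence all but $o(n^{v(H)})$ placements of $V(H)$ extend to $F$ in her graph.

Now proceed as above, declaring the pairs claimed so far defective. In $D'_t$ use only configurations on extendable placements. Breaker must still answer these. The other configurations with body in $M$ have expected number $o(n^2/p)$, so they can be absorbed into $Y$ in (7). This proves Lemma 2.2. $\square$

## 6 From the Model to the Reserve Game (Proof of Lemma 2.3)

### 6.1 The Strategy

Breaker spends $\varepsilon/p$ deletions per turn on keeping $M$ $K$-tame. This gives the degree bound, with $3K$ in place of $K$. Choose
$$\rho,\tfrac1K\gg\tfrac1\kappa\gg\beta\gg\alpha\gg\tau\gg\theta\gg\gamma\gg\tfrac1R\gg\zeta\gg\tfrac1L\gg\delta=h\gg x .$$
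Here $C$ depends only on $H,c,\varepsilon,\kappa$. Breaker runs the model, choosing Maker's moves there himself against an optimal model Breaker. His rule is random. By determinacy, it suffices that it succeeds with positive probability against each fixed Maker strategy.

**Epochs.** An *epoch* ends at the first of Maker's retaggings at which $\|M/p\|_1+\|\mu\|_1+\|1-B\|_1$ has grown by $\theta$ since it began. The number of epochs is at most $J=C/\theta$.

The *load* of a vertex is the total $L^1$ change of its rows of $M/p$, $\mu$ and $B$ in the current epoch. A vertex is *fast* if its load exceeds $\tau$, and *slow* otherwise.

Epoch $j$ has a partition $\mathcal P_j$, with $\mathcal P_1$ trivial. It refines $\mathcal P_{j-1}$, satisfies Lemma 3.5 with precision $\gamma$ for the initial $\mu,W$ of the epoch, and meets one more condition stated in Section 6.2. At a retagging the fast vertices get one tag, and the others are tagged by their classes.

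Let $d^\circ(u,\cdot)$ be $d(u,\cdot)$ computed with the current entries of $\mu,W$ at $u$, and with their values at the start of the epoch elsewhere. Let $\bar d(u,\cdot)$ be its average over $\mathcal P_j$. Call $(u,z)$ *irregular* when $|d^\circ-\bar d|(u,z)>\varepsilon/10$.

For slow $z$, put $a(u,z)=B(u,G)$, where $G$ is the target of the step formed by $u$ and the tag class of $z$.

**A turn.** Maker claims $e=uz$. The rules below ensure that we can name the ends so that $z$ was slow, and then $a(u,z)\ge\zeta$. We call $u$ the *centre* of $e$. With probability $1/(x\,a(u,z)\,np)$, make the corresponding step in the model and obtain the reply. The unclosed pairs that $B$ loses join a *queue*.

Put $D=D(e;M,X)$. Breaker deletes all threats, and deletes $(c+2\varepsilon)/p-D$ pairs from the queue and from the board. He then pays to delete enough further pairs to reduce the queue to $\sqrt x\,n$.

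Finally, after any retagging that is due, he pays to delete every free pair that satisfies one of the following in some orientation $uz$.

- **(R1)** Both ends are fast.
- **(R2)** $z$ is slow and $a(u,z)<\zeta$, or $u$ has made $L/x$ steps.
- **(R3)** $pD(uz;M,X)>d(uz)+\varepsilon/10$.
- **(R4)** $(u,z)$ is irregular.
- **(R5)** $d(uz)>c+\varepsilon/2$.

Every remaining pair has $pD\le c+\varepsilon$, so this is legal play. It remains to bound the payment.

### 6.2 The Model Follows the Board

Between retaggings, $\|\mu\|_1$ grows by at most $2\delta$. The cuts have total size at most $(c\delta+2h)n$, so $\|1-B\|_1$ grows by at most $C\delta$. Each edge triggers a step with probability at least $1/(xnp)$, so a.a.s. $\|M/p\|_1$ also grows by at most $C\delta$.

Thus an epoch has total change at most $2\theta$, and at most $2\theta n/\tau$ fast vertices. At any time, at most $C\delta n/\tau$ vertices tagged as slow have load above $2\tau$.

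For each $u$, divide the edges of epoch $j$ with centre $u$ into consecutive segments of $\tau np$ edges. Let row $u$ of $D_{ji}$ be the indicator of the $i$th segment divided by $p$, minus the increments of $\mu(u,\cdot)$ that it triggered. The remaining condition on $\mathcal P_{j+1}$ is
$$\|D_{ji}-D_{ji}\Pi_{j+1}\|_\square\le\gamma\quad\text{for all }i\le C/\tau.$$
By (T3) and weak regularity, all conditions can be met with fewer than $R$ classes.

For $P\in\mathcal P_j$, the quantity $D_{ji}(u,P)$ is a sum of at most $Cnp$ martingale increments, each of variance at most $x/(np)$. So with probability at least $0.9$ we have $\|D_{ji}\Pi_j\|_\square\le\gamma$ for all $j,i$.

A column $z$ receives real edges only while $z$ is slow. It receives at most $\delta$ of model mass after the last retagging at which $z$ was slow. Hence $\sum_i|D_{ji}|(V,z)\le3\tau$.

Apply Lemma 3.6. In a given row of $M_t/p-\mu_t$, its first conclusion controls the complete segments centred at that vertex. It also controls the incomplete segment, whose real mass is at most $\tau$ and whose model mass is at most $\tau+|D_{ji}(u,V)|$. The second conclusion controls the contributions of other centres in complete epochs. In the current epoch these are at most $3\tau$. Therefore
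$$\|M/p-\mu\|_*\le C\sqrt\tau+CJ\gamma/\tau\le\alpha .$$

Let $X^+_t$ be the set of unclosed pairs that have $B=1$ or are in the queue. This path decreases and contains the free pairs. By Lemma 3.4(b), Observation 4.1 and (2), $\|X^+-W\|_*$ is small enough for Lemma 3.4(a). So
$$\big\|\max_t|pD(\cdot\,;M_t,X^+_t)-d_t|\big\|_1\le\beta.\tag{8}$$

### 6.3 The Payment Is Small

We measure payments in units of $n^2$. Rule (R1) costs at most $J(2\theta/\tau)^2\le C\theta/\tau^2$. By (8), rule (R3) costs at most $C\beta$.

For (R2), fix $u$, an epoch and a class. Its slow part only shrinks. When the rule first applies, the free pairs concerned comprise fewer than $\zeta n$ pairs in the target, at most $\sqrt x\,n$ in the queue, and pairs with $\mu=\kappa$. Since $\|\mu\|_1\le K+1$, the total cost is at most $JR(\zeta+\sqrt x)+(K+1)/\kappa$. A vertex makes at most $C/(x\zeta)$ steps in expectation. So with probability at least $0.9$, exhausted vertices cost at most $C/(\zeta L)$.

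For (R4), monotonicity lets us split an epoch, for each $u$, into $C$ intervals on which $d^\circ(u,\cdot)$ moves by at most $\varepsilon/40$ pointwise. Lemma 3.5 then shows that at most $CJ\gamma n^2$ pairs are ever irregular.

For (R5), split time for each $u$ into $C$ intervals on which row $u$ and the whole of $\mu,W$ change sufficiently little. By (L), a pair deleted under (R5) already had $d>c+\varepsilon/4$ at the later of the starts of the current intervals of its ends. It then lay in $X^+$. So the third term of (3) bounds the cost by $C(h+\sqrt x)$.

**The queue.** By Lemma 3.4(b), Observation 4.1 and (2), the numbers of pairs queued by the cuts exceed $n$ times their sizes by at most $(\beta+o(1))n^2$ in total. By (3), the numbers queued in the steps therefore exceed $n$ times their incomes by at most $(2h+\beta+o(1))n^2$ in total.

Consider the step triggered by $e=uz$. By (R3), (R4) and (L), we have $pD\le\bar d(u,z)+3\varepsilon/10$. Hence $d(u,w)\ge pD-\varepsilon/2$ for every $w$ in the target, unless $(u,w)$ is irregular or $w$ has load above $2\tau$. So $n$ times the income is at most the *main arrival*
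$$n\,x\,a(u,z)\big((c-pD)_++\varepsilon/2\big),$$
apart from exceptional contributions. Over the whole game these total at most $C(J\gamma+L\delta/\tau)n^2$.

Additional arrivals raise the overflow by at most their number, so it remains to consider a queue fed by main arrivals alone. Let $\xi$ be the arrival minus the service in one turn. Conditionally on the past and on $e$, we have $\mathbb E\xi\le0$ and $\mathbb E\xi^2\le Cxn/p$. If the length passes from $y$ to $y'$ with overflow $o$, then
$$y'^2+2\sqrt x\,n\,o\le(y+\xi)^2 .$$
Summing over at most $Cn^2p$ turns, the expected total overflow is at most $C\sqrt x\,n^2$.

By Markov's inequality and the choice of constants, the whole payment is at most $\rho n^2$ with positive probability. $\square$

## 7 Removing the Reserve (Proof of Lemma 2.4)

### 7.1 Expansion and Boxes

**Lemma 7.1.** *Let $S_0,S_1,S_2\subseteq V(F)$ be disjoint, with $S_1,S_2$ nonempty, and let $F$ be safe over $S_0\cup S_1$ and over $S_0\cup S_2$. Put*
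$$N=n^{\dim F-\dim S_0},\qquad N_i=n^{\dim(S_0\cup S_i)-\dim S_0}.$$
*There is $0<\gamma\le\gamma_0$ such that the following holds in a $K$-tame graph. Fix a placement of $S_0$, and sets of at most $yN_i$ placements of $S_i$ for $i=1,2$. Then $O_K\big(yN(y^\gamma+n^{-\gamma})\big)$ embeddings of $F$ use these placements.*

**Proof.** Suppose that there are $\omega yN$ embeddings, with $\omega\ge n^{-\gamma_0}$. View them as edges of a bipartite multigraph on the two sets, and put $\Delta_i=N/N_i$. Repeatedly deleting vertices of low degree leaves a nonempty subgraph with degrees at least $\omega\Delta_i/4$ on side $i$.

Let $F'$ be the chain of $2k$ copies of $F$ that share $S_0$ and are glued alternately along $S_2$ and $S_1$. By (E), a partial chain can be continued in at least $\omega\Delta_i/8$ ways that avoid its earlier vertices. So some two placements of $S_1$ are joined by at least
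$$(\omega/8)^{2k}(\Delta_1\Delta_2)^k/(yN_1)$$
chains.

For large $k$, the graph $F'$ is safe over the union of $S_0$ and its two ends. To see this, compute the dimension of a larger set $A$ copy by copy. Since $\dim$ is submodular, each copy adds at least $\gamma_0$, unless it adds no vertex of $A$. If every copy adds a vertex, $\dim A$ is large. Otherwise $A$ misses an inner gluing set. It then falls into two parts meeting only in $S_0$, and we run the computation from each end.

By (E), there are therefore $O((\Delta_1\Delta_2)^k/N_1)$ such chains. Hence $\omega=O(y^{1/(2k)})$. $\square$

**Lemma 7.2.** *Items have nondecreasing weights, initially zero, and at most $Ja$ items ever have positive weight. After each period, the $a$ heaviest remaining items of positive weight are removed (all of them, if there are fewer). Suppose that any $ja$ items gain at most $ja\,\omega(j)$ in total during any $j$ consecutive periods. Then after each removal every remaining weight is at most $2\sum_j\omega(j)$, where $j$ runs over the powers of two up to $2J+4$.*

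**Proof.** Pad with idle initial periods and with dummy items of weight zero. Let $s_j$ be the average weight, at removal, of the items in the last $j$ removals. All remaining weights are at most $s_1$.

These $ja$ items were available at each of the $j$ preceding removals, with average weight at least $s_j-2\omega(2j)$. So $s_{2j}\ge s_j-\omega(2j)$.

For some $2\le i\le J+2$, the $i$th last removal left no positive weight. For the power of two with $j<i\le2j$ we get $s_j\le2\omega(2j)$. Now sum the inequalities. $\square$

### 7.2 The Strategy

Put $b=c/p$ and $a=\lceil\varepsilon/p\rceil$. Breaker will keep $M$ tame, and $C$ now depends only on $H,c,\varepsilon,K$. Choose $1/C\gg\sigma\gg\sigma_1\gg\rho$.

**Simulations.** A *simulation* is an imagined play of the reserve game. Each real edge of Maker is either *fed* to it as her next move or is *foreign* to it. A pair that ceases to be free in the simulation, but is still free on the board after the response described below, is from then on a *phantom*.

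A pair $e$ is *spoiled* if it is a phantom, or if more than $a$ configurations on $e$ have a phantom as marked edge and a body of fed edges. Let $y(e)$ count the configurations on $e$ whose body lies in $M$ and contains a foreign edge. A free unspoiled pair is free in the simulation, and satisfies
$$D(e;M,X)\le b+a+y(e).\tag{9}$$

In the *main simulation* Breaker uses the given strategy. Let $\mathrm{pay}(u)$ be the least further payment he can guarantee there if Maker plays only at $u$ from now on.

At the outset and after each fed move, while some $u$ has $\mathrm{pay}(u)>\sigma n$, an imaginary Maker plays at $u$ and forces a payment above $\sigma n$. There are at most $\rho n/\sigma$ such episodes, each of at most $Knp$ moves. Thus $\mathrm{pay}(u)\le\sigma n$ for all $u$ at the end of every turn.

**Sick vertices.** Give a pair at $u$ weight $1$ if it is in $M$, weight $1/(a+1)$ if it is free, and weight $0$ otherwise. Consider the configurations on pairs at $u$ such that

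- the body edges not at $u$ lie in $M$, and
- one of these edges is foreign, or the marked edge is a phantom.

Weight each by the product of the weights of its body edges at $u$, and let $\Psi_u$ be $p/n$ times the total weight. A free edge amounts to an omitted edge and a factor $O(p)$. So (E) and Lemma 7.1 apply to these weighted counts.

A vertex $u$ is *healthy* until, in the main simulation,
$$\Psi_u+\frac{\#\{\text{foreign edges at }u\}}{np}+\frac{\#\{\text{phantoms at }u\}}n>\sigma.\tag{10}$$
From then on it is *sick* and has its own simulation. This is a copy of the main simulation at the end of the previous turn, with Maker's latest edge declared foreign. In it Maker plays only at $u$, and Breaker pays at most $\sigma n$. We now compute $\Psi_u$ in this simulation, using only the inherited phantoms. By (E), initially $\Psi_u\le\sigma+o(1)$.

A vertex may fall sick during the imaginary episodes at the outset. It then uses the image of the main simulation under a transposition with a healthy vertex, which exists by Claim 7.3. This is legitimate because the board is still empty.

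The *owner* of a pair is the simulation of the end that fell sick first, with ties broken by a fixed order. If both ends are healthy, the owner is the main simulation. Unless stated otherwise, "spoiled" and $y(e)$ refer to the owner. A free pair becomes permanently *active* when it is spoiled or has $y(e)>a$. We maintain the following invariant.

> **(I)** At Maker's turn, every free pair has $y(e)\le2a$ and $D(e;M,X)\le b+3a$.

**The response.** If Maker's edge $e$ is unspoiled, Breaker feeds it to its owner. He claims all threats, and then pairs deleted in the simulated reply, up to $b+3a$ pairs in total.

By (I) he can claim all threats. If $e$ is fed, at most $3a$ threats lie outside the simulated reply. So the reply creates no more phantoms than its payment. He then runs the imaginary episodes, updates the sick vertices, and updates the active pairs, in this order.

**Side tasks.** He next spends $a$ claims on each of the following tasks. Tasks 3, 4 and 6 are performed at both ends $u$ of $e$.

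1. Keep $M$ tame.
2. Claim pairs spoiled in the main simulation.
3. If $u$ is sick, claim *debts* of $u$. These are the pairs at $u$ that are spoiled in its simulation or lead to a vertex that fell sick earlier.
4. If $u$ is sick, greedily claim the pairs at $u$ whose loss reduces $\Psi_u$ most.
5. Clear all free pairs at selected sick vertices, as specified in Claim 7.4.
6. Claim active pairs at $u$, as specified in Section 7.4.
7. Claim active pairs anywhere, as specified in Section 7.4.

This uses at most $b+13a$ claims per turn. It remains to prove (I). We assume that it has held so far.

### 7.3 There Are Few Exceptions

**Claim 7.3.** *Fewer than $\sigma_1n$ vertices are sick.*

**Proof.** The main simulation has at most $C\rho n^2/\sigma$ phantoms. By (E), it has at most $C\rho n^2/\sigma$ spoiled pairs. If Maker claims one after her first turn, then Task 2 has just removed $a$ others. So she claims at most $C\rho n^2p/\sigma$ of them. Every other foreign edge meets a vertex that is already sick.

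Suppose that $S$ is the set of the first $j=\sigma_1n$ sick vertices. When the last of them falls sick, there are at most $Cjnp$ foreign edges. Sum the left side of (10) over $S$, taking each vertex at the moment it falls sick.

The phantoms, and the claimed spoiled pairs incident to the vertex concerned, contribute at most $C\rho n/\sigma$. The other incident foreign edges lie inside $S$, and by (T3) they contribute at most $C\sigma_1j$.

For the foreign edges in $\Psi_u$, use Lemma 7.1 with $S_0=\emptyset$, with $S_1$ the vertex $u$, and with $S_2$ a body edge avoiding it. They contribute at most $Cj(\sigma_1^\gamma+o(1))$. The total is less than $\sigma j$, a contradiction. $\square$

**Claim 7.4.** *Task 5 can be played so that $\Psi_u\le2\sigma$ for each sick $u$ that still has a free pair.*

**Proof.** For a free pair $g$ at $u$, let $w(g)$ be the contribution to $\Psi_u$ of the configurations with $g$ in the body. If Maker claims $g$, then $\Psi_u$ rises by $a\,w(g)$.

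The preceding execution of Task 4 at $u$ lowered $\Psi_u$ by at least $a$ times the value that $w(g)$ had then. Since that time, $w(g)$ has grown only through configurations entering the sum when Maker claimed an edge not at $u$.

Let $I_u$ be the total contribution of the configurations that have entered since $u$ fell sick, together with the rise they cause at Maker's next move at $u$. A single move at $u$ raises $\Psi_u$ by $O(1/(np))$, by (E). Hence $\Psi_u\le\sigma+I_u+o(1)$.

Use periods of $\lceil n/a\rceil$ turns. In $j$ periods Maker claims at most $Cjnp$ edges. Apart from $O(1/(np))$ for her first move at $u$, the gain of $I_u$ comes from configurations containing one of these edges away from $u$. By Lemma 7.1, applied as in Claim 7.3, any $j$ vertices gain at most $Cj((j/n)^\gamma+n^{-\gamma})$.

After each period, select the remaining vertex with the largest positive $I_u$, and clear it during the next period. By Lemma 7.2, with one item per removal, and by Claim 7.3, we have $I_u\le C\sigma_1^\gamma+o(1)$ until $u$ is cleared. $\square$

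**Claim 7.5.** *The active pairs form a graph of maximum degree at most $C\sigma n$.*

**Proof.** By (E), a pair is the marked edge of at most $C/p$ configurations with body in $M$, and a body edge of at most $C/p^2$.

While $u$ is healthy, (10) fails. So at most $C\sigma n/p$ configurations on pairs at $u$, with body in $M$, have a phantom as marked edge or a foreign body edge. Hence at most $C\sigma n$ pairs at $u$ become active while owned by the main simulation.

Now let $u$ be sick. Its simulation creates at most $\sigma n$ new phantoms. By Claim 7.4, at most $C\sigma n$ pairs at $u$ become spoiled in it. With Claim 7.3, this shows that $u$ has at most $C\sigma n$ debts in total.

New debts arise only when Maker plays at $u$, and Task 3 follows every such move. So she claims at most $1+C\sigma n/a$ debts. All her other moves at $u$ are fed to its simulation. Thus at most $C\sigma np$ edges at $u$ are foreign to it.

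By Claim 7.4 again, at most $C\sigma n$ pairs become active while owned by this simulation. Finally, at most $\sigma_1n$ pairs at $u$ are owned by the simulations of other vertices. $\square$

### 7.4 Active Pairs Are Removed in Time

For an active pair $uw$, split the growth of $D^\circ(uw)$ since its activation into three weights. They record the growth due to Maker's edges at $u$, at $w$, and disjoint from $uw$.

In Task 6, the items are the pairs at $u$, with the weights due to edges at $u$. A period is one move of Maker at $u$, and Breaker removes the $a$ heaviest items. Apply Lemma 7.1 to $H-e-f$, with $S_0=\{u\}$, with $S_1$ the other end of $e$, and with $S_2$ the other end of a body edge at $u$. This verifies the hypothesis of Lemma 7.2 with
$$\omega(j)=\frac Cp\left(\Big(\frac j{np}\Big)^\gamma+n^{-\gamma}\right),\qquad J=C\sigma np,$$
where the value of $J$ comes from Claim 7.5.

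In Task 7, the items are all pairs, with their third weights, and a period is one turn. Lemma 7.1, with $S_0=\emptyset$, $S_1=e$ and $S_2$ a disjoint body edge, gives the same formulas with $n^2p$ in place of $np$.

By Lemma 7.2, each weight of a free pair is at most $(C\sigma^\gamma+o(1))/p\le a/4$. The turn of activation adds only $o(1/p)$. So $D^\circ(e)$ has grown by at most $a$ since $e$ was last inactive.

At that time $y(e)\le a$, and $D(e;M,X)\le b+2a$ by (9). Neither quantity grows faster than $D^\circ(e)$, even when the owner changes. This proves (I). Breaker therefore claims every threat and wins. $\square$

## 8 Random Graphs (Proof of Lemma 3.2)

Fix $\ell$ and put $\varrho=K_0p$. We construct a multilinear polynomial $\Phi$ in the edge indicators, with nonnegative coefficients, such that $\mathbb E\,\Phi(G(n,\varrho))=o(1)$ and every $M$ with $\Phi(M)<1$ is $(K,\ell)$-tame. Part (a) then follows from Markov's inequality.

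**(T1).** We use moments, as in [14]. Let $Y$ count the extensions of a placement of $S$, and let $s=\lceil\log^2n\rceil$. Choose $s$ extensions in succession, classifying each by the set $A\supseteq S$ of vertices mapped to vertices already used. This gives $\mathbb EY^s\le y^s$, where
$$y=\sum_{A\supseteq S}(s\,v(F))^{|A\setminus S|}K^{e(F)}n^{\dim F-\dim A}.$$
Include $(Y/2y)^s$ in $\Phi$ for every placement.

**(T2).** Include the number of copies of $F$ divided by $n^{\dim F}\log n$.

**(T3).** Let $F$ be thin, with kernels $0\le\nu\le K+M/p$ on its edges. The *dual function* $\varphi$ at an edge $g$ is the density of $F-g$ rooted at $g$. Since $F$ is safe over $g$, (E) bounds $\varphi$ by a constant $C_0$.

Put $q=pn^{-\gamma_0/\ell^2}$. Independently replace each entry $\nu(u,w)$ of each kernel by $1/q$ with probability $q\nu(u,w)$, and by $0$ otherwise. This gives an unbiased estimate $\varphi'$ of $\varphi$. Only pairs of embeddings that agree on a set $A\supsetneq g$ contribute to its variance. For such a pair, bound the second factor on each edge inside $A$ by $1/q$, and use (T1) with root set $A$. Uniformly in the roots, the variance is at most
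$$(\log n)^{O(1)}\,(p/q)^{\ell^2}\max_{A\supsetneq g}n^{\dim g-\dim A}=o(1).$$

Let $\mathcal F$ consist of the indicators of rectangles and of all functions $\min(\varphi'/C_0,1)$ arising from $\{0,1/q\}$-valued kernels with supports of size at most $n^2q\log n$. This family does not depend on $M$, and $\log|\mathcal F|\le n^{2-\Omega(1)}p$. Every $\varphi/C_0$ is within $o(1)$ of a member in $L^1$ with respect to the weight $1+M/p$.

Let $\psi$ be the positive part of an average of $\lceil\log n\rceil$ members of $\pm\mathcal F$, symmetrized. For every such $\psi$ include in $\Phi$ the term
$$\exp\Big(\sum_{e\in M}\psi(e)-2\varrho\sum_e\psi(e)-\frac{n^2p}{\log n}\Big).$$
Its expectation is at most $e^{-n^2p/\log n}$, so these terms have total expectation $n^{-\omega(1)}$. If $\Phi(M)<1$, then
$$\langle1+M/p,\psi\rangle\le K\langle1,\psi\rangle+o(1).$$
By sampling, this extends to the positive parts of all convex combinations of members of $\pm\mathcal F$. For admissible $\nu$, the minimax theorem now gives
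$$\min_{0\le\nu^\circ\le K}\ \max_{\varphi\in\pm\mathcal F}\langle\nu-\nu^\circ,\varphi\rangle
=\max_{\psi\in\operatorname{conv}(\pm\mathcal F)}\big(\langle\nu,\psi\rangle-K\langle1,\psi_+\rangle\big)=o(1).$$
The rectangles give the cut norm bound. Replacing the kernels on $F$ one at a time, each change is an inner product with a dual function, and so is $o(1)$. This proves (T3).

**Part (b).** Following [3, 8], let the *potential* of a position be the expected value of $\Phi$ when each free pair is added to $M$ with probability $\varrho$. Let $w(g)$ be the part due to the monomials containing the free pair $g$.

Breaker repeatedly deletes a pair of largest weight. If Maker then claims $g$, the potential rises by $(1/\varrho-1)w(g)$, which is at most what he has just removed. Further deletions only help him.

It remains to consider Maker's first move. It multiplies the parts for (T1) and (T3) by at most $1/\varrho$, and they remain $o(1)$. By symmetry, it multiplies the part for (T2) by $1+o(1)$. So $\Phi(M)<1$ throughout the game. $\square$

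## 9 Summary, Further Remarks, Glossary

Theorem 1.1 proves the Bednarska–Łuczak conjecture for graphs with a cycle and a unique densest subgraph. Two questions remain.

**Question 9.1.** What is $c_H$ for $H=C_4$ or $H=K_4$?

Our comparison argument uses compactness and does not identify optimal strategies.

**Question 9.2.** Does the conjecture hold when several subgraphs attain $m_2(H)$?

In that case Breaker need not prevent every copy of a densest subgraph. A model would then have to record how such copies cluster.

### Glossary

| Symbol | Meaning |
|---|---|
| $p=n^{-1/m}$ | the scale of Maker's density; the bias is $c/p$ |
| $M,\ X$ | Maker's graph and the free pairs |
| $N_M,\ D$ | numbers of closing copies and of configurations |
| $\mu,\ W,\ \lambda,\ d$ | dense counterparts of $M/p,\ X,\ N_M,\ pD$ |
| $B$ | the pairs not yet cut in the model |
| $\kappa,\ L$ | the cap on $\mu$, and $x$ times the cap on steps at a vertex |
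| $x,\ \eta$ | the height of a step and the nominal size of a cut |
| $R,\delta;\ R',\delta'$ | tagging parameters of Maker and of Breaker |
| $\rho,\ h$ | bounds on the payment and on the penalty |

The constants are chosen in the order
$$c,\varepsilon\ \to\ K\ \to\ \rho\ \to\ \kappa\ \to\ R\ \to\ L\ \to\ \delta,h\ \to\ x\ \to\ \eta\ \to\ R',\delta'\ \to\ n .$$
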